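\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\al}{{\alpha}}
\newcommand{\de}{{\delta}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\ka}{{\kappa}}
\newcommand{\ph}{{\varphi}}
\newcommand{\lm}{{\lambda}}
\newcommand{\gm}{{\gamma}}

\begin{document}
\title[A Haagerup inequality in rank two]{A Haagerup inequality for
buildings and symmetric spaces of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every group acting properly and cocompactly on a
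$2$-dimensional Euclidean building has the property of rapid decay. The same
holds for symmetric spaces of rank two, and for finite products of such
buildings, such symmetric spaces and Gromov hyperbolic spaces. This confirms
Valette's conjecture for all semisimple groups whose simple factors have rank
at most two. As consequences we obtain norm estimates and lower bounds on the
density of states for periodic operators on buildings, as well as new cases of
the Baum-Connes conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Upper curvature bounds on a discrete space have strong spectral consequences.
For planar tessellations we refer to the survey \cite{Kel} and to the recent
article \cite{Na}. Keller, Peyerimhoff and Pogorzelski \cite{KPP} extended much
of this theory to a class of polygonal complexes whose main examples are the
$2$-dimensional Euclidean and hyperbolic buildings. Among other things they
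estimate the bottom of the spectrum of the Laplacian. They also observe that
the Euclidean buildings of types $\widetilde C_2$ and $\widetilde G_2$ have
corners of positive combinatorial curvature, although their face curvature
vanishes.

One would like non-positive curvature to control not only the Laplacian, but
all operators which are invariant under a cocompact group $\Gamma$. The
estimate in question is Haagerup's inequality
\begin{equation}\label{e:RD}
  \|u*v\|_2\le C(1+t)^{\ka}\|u\|_2\|v\|_2,
\end{equation}
for $u,v\in\ell^2(\Gamma)$ with $u$ supported in the ball of radius $t$. Groups
which satisfy it are said to have \emph{rapid decay}. It holds for free groups
\cite{Ha} and for Gromov hyperbolic groups \cite{Jo,dlH}. Valette conjectured
that it holds for all groups acting properly and cocompactly on a Euclidean
building or on a symmetric space of non-compact type, see \cite{Va,Ch2}. By a
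theorem of Lafforgue \cite{La2}, this would imply the Baum-Connes conjecture
for these groups.

In higher rank, Ramagge, Robertson and Steger \cite{RRS} proved \eqref{e:RD}
for buildings of types $\widetilde A_1\times\widetilde A_1$ and
$\widetilde A_2$. Lafforgue \cite{La1} adapted their method to $SL_3(\R)$ and
$SL_3(\C)$. Chatterji \cite{Ch1} treated the other two symmetric spaces of type
$A_2$, and products of spaces of this type and of rank one. For partial results
on other buildings see \cite{Ta}. To our knowledge the conjecture has remained
open for every irreducible type of higher rank except $A_2$. In particular,
this concerns the two exceptional types of \cite{KPP}.

In this article we settle rank two. We prove \eqref{e:RD} for uniform lattices
on all finite products of $2$-dimensional Euclidean buildings, symmetric spaces
of rank two and Gromov hyperbolic spaces (see Theorem~\ref{t:main}). The
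buildings are not assumed to come from algebraic groups.

Section~\ref{s:basics} contains the basic notions. Inequality \eqref{e:RD}
follows from a logarithmic bound for the \emph{defect} of a random triangle in
$\Gamma$. This is twice the entropy of the triangle minus the entropies of its
three sides. Section~\ref{s:geometry} is about triangles in the asymptotic
cones of our spaces. They span non-positively curved polygonal discs with three
corners, and a maximum principle shows that the position of such a disc is
determined by its corners.

The main theorem is proved in Section~\ref{s:spectrum}. We glue two copies of a
random triangle along a side and cut the resulting quadrilateral along the
other diagonal. On average this preserves the area and does not decrease the
defect. It also doubles an angle. After a preparation all angles are at least
$\pi/6$, so one of the triangles collapses after three steps. Since the defect
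is controlled by the square root of the area, we gain a definite factor. Each
step loses only a bounded amount of entropy, because our spaces have finite
Nagata dimension at large scales. This is why the final bound is polynomial.
We then derive spectral estimates for periodic operators on buildings (see
Theorem~\ref{t:periodic}).

Several ingredients come from earlier work. Gluing two triangles along a side
is the key step of \cite{RRS,La1}. Centers of triangles are used in most proofs
of rapid decay, see \cite{Sa}, and asymptotic cones were applied to rapid decay
in \cite{DS}. The duality between entropy inequalities and multilinear
inequalities is found in \cite{CC}. Conditionally independent copies are a
standard tool of information theory \cite{ZY}.

The final Section~\ref{s:examples} lists the groups which are covered and draws
the conclusion for the Baum-Connes conjecture. Our method gives no explicit
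exponent $\ka$, and it leaves irreducible spaces of rank at least three open.


\section{Basic definitions}\label{s:basics}

In this section we first fix the class of spaces and groups. Then we introduce
the entropy of random configurations and the defect of a random triangle.

\subsection{Spaces of small rank}

\begin{dfn}[Small rank]
A \emph{space of small rank} is a finite product $X=\prod_\al X^\al$, with the
Euclidean product metric, in which every factor is one of the following:
\begin{itemize}
\item[(X1)] a locally finite $2$-dimensional Euclidean building with its CAT(0)
metric,
\item[(X2)] a symmetric space of non-compact type and rank two,
\item[(X3)] a proper geodesic Gromov hyperbolic space.
\end{itemize}
A \emph{uniform lattice} on $X$ is a group $\Gamma$ acting isometrically on
every factor such that the diagonal action is properly discontinuous and
cocompact.
\end{dfn}

We fix such $X$ and $\Gamma$ and a point $o\in X$, and we put
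$B_t=\{g\in\Gamma\mid d(o,go)\le t\}$. The group $\Gamma$ is finitely generated
and the orbit map is a quasi-isometry. In particular, $\log|B_t|$ grows at most
linearly. We say that $\Gamma$ has \emph{rapid decay} if there are $C,\ka>0$
such that \eqref{e:RD} holds whenever $u$ is supported in $B_t$.

The next lemma lets us round a point which is known only approximately.

\begin{lemma}\label{l:round}
There is $L\ge1$ such that for every $r\ge1$ there is an equivariant map
$\pi_r:\Gamma\times X\to\Gamma$ with the following properties. We have
$d(p,\pi_r(g,p)o)\le Lr$, and $\pi_r(g,\cdot)$ takes at most $L$ values on each
set of diameter at most $r$.
\end{lemma}

\begin{proof}
For every factor there is $c$ such that, for all $r\ge1$, the factor has a
partition into sets of diameter at most $cr$, of which at most $c$ meet any
given set of diameter at most $r$. Indeed, Euclidean buildings and homogeneous
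Hadamard manifolds have finite Nagata dimension \cite[Section~3]{LS}, which
gives this property for all $r>0$. A factor of type (X3) is proper and
cocompact, so it has bounded growth. By \cite{BS} it embeds
quasi-isometrically into a real hyperbolic space, and it inherits the property
for $r\ge1$.

Take the product partition of $X$. For every piece choose a group element $h$
such that $ho$ is at uniformly bounded distance from the piece, and put
$\pi_r(e,p)=h$ on this piece. Finally, let $\pi_r(g,p)=g\pi_r(e,g^{-1}p)$.
\end{proof}

For a point $p$ of a single factor we define $\pi_r(g,p)$ by completing $p$
with the remaining coordinates of $go$.

\subsection{Entropy of random tuples}\label{s:entropy}

All probability spaces are finite and have no samples of probability zero. A
\emph{tuple} is a random variable with values in $\Gamma^k$ for some $k\ge1$. A
\emph{random point} has values in $X$ or in one of its factors. Only relative
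positions will matter: nothing changes if, for each sample separately, all
tuples and points are moved by one element of $\Gamma$. Thus we can always
\emph{normalize at} a tuple $E$, that is, arrange that its first entry is $e$.

We write $H(A)$ for the Shannon entropy of the $\Gamma$-orbit of the tuple $A$,
and we put $H(A\mid E)=H(A,E)-H(E)$. After normalizing at $E$ this is the
ordinary conditional entropy. Hence, the usual rules for entropy apply as long
as all terms are conditioned on a common group element. In particular,
\begin{equation}\label{e:submod}
  H(A)\le H(A,E),\qquad H(A,A',E)\le H(A,E)+H(A',E)-H(E).
\end{equation}
We use three operations.

\emph{Conditioning.} Split the probability space into $N$ events. The average
of the entropies of $A$ under the conditioned measures lies between
$H(A)-\log N$ and $H(A)$.

\emph{Copying.} Normalize at $E$ and draw two samples with the same value of
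$E$, independently given this value. Variables evaluated on the second sample
carry a star. We call this the \emph{copy over $E$}.

\emph{Rounding.} Normalize at $E$. For a random point $p$, let $R(p\mid E)$ be
the largest distance between the values of $p$ on two samples with the same
value of $E$. If $g$ is an entry of $E$ and $r\ge\max\{1,R(p\mid E)\}$, then
$\pi_r(g,p)$ takes at most $L$ values for given $E$. Conversely,
$R(p\mid A)\le2Lr$ for every tuple $A$ which has $\pi_r(g,p)$ as an entry.

\subsection{The defect of a random triangle}

\begin{dfn}[Defect]
A \emph{random triangle} consists of \emph{vertex tuples} $V_1,V_2,V_3$ and
\emph{side tuples} $E_1,E_2,E_3$ such that $V_j$ is a subtuple of $E_i$ for
$j\neq i$. Its \emph{defect} is
$$\de=2H(V_1,V_2,V_3)-H(E_1)-H(E_2)-H(E_3).$$
\end{dfn}

A random triple $x=(x_1,x_2,x_3)$ in $\Gamma$ gives a random triangle with
$V_i=x_i$ and $E_i=(x_j,x_k)$, where $\{i,j,k\}=\{1,2,3\}$. For $t\ge0$ let
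$$M(t)=\sup\{\de(x)\mid d(x_io,x_jo)\le t
  \text{ for all $i,j$ and all samples}\}.$$
By \eqref{e:submod} we have $M(t)\le2\log|B_t|$. So there are $a_0,\lm_0>0$
with
\begin{equation}\label{e:linear}
  M(t)\le a_0+\lm_0t,\qquad t\ge0.
\end{equation}

A random triangle with an approximate center can be replaced by a small one.

\begin{lemma}\label{l:center}
Consider a random triangle and a random point $p$ of $X$. If $r\ge1$ and
$R(p\mid E_i)\le r$ for $i=1,2,3$, then $\de\le M(2Lr)+6\log L$.
\end{lemma}

\begin{proof}
Let $g_j$ be the first entry of $V_j$ and $x_j=\pi_r(g_j,p)$. Then
$\de(x)\le M(2Lr)$, and $H(x_j\mid E_i)\le\log L$ for $j\ne i$. Han's
inequality \cite{Han}, conditioned on $x$, gives the first step in
\begin{align*}
  2H(V_1,V_2,V_3\mid x)&\le\sum_iH(V_j,V_k\mid x)
  \le\sum_iH(E_i\mid x_j,x_k)\\
  &\le\sum_i\big(H(E_i)+2\log L-H(x_j,x_k)\big).
\end{align*}
It remains to use $H(V_1,V_2,V_3)\le H(x)+H(V_1,V_2,V_3\mid x)$.
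\end{proof}


\section{Geometry}\label{s:geometry}

In this section we study polygonal discs in the asymptotic cones of our spaces.
Neither the group nor probability plays a role here.

\subsection{Asymptotic cones}

The asymptotic cones of a factor of type (X3) are real trees. Throughout this
section $Y$ is an asymptotic cone of a factor of type (X1) or (X2). By Kleiner
and Leeb \cite[Section~5]{KL}, $Y$ is a possibly non-discrete Euclidean
building of dimension two. Its finite Weyl group is that of the factor, so it
is dihedral of order $2m$ with $m\le6$. We need the following facts from
\cite[Section~4]{KL}.
\begin{itemize}
\item[(Y1)] $Y$ is CAT(0). Two segments which leave a point at angle zero share
an initial piece.
\item[(Y2)] The space of directions at each point is a generalized $m$-gon with
edges of length $\pi/m$. In particular, it is a metric graph of girth $2\pi$.
If the direction of a segment at one of its points is a vertex of this graph,
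then the same holds at all its points.
\item[(Y3)] Every segment lies in an apartment. Two apartments intersect in a
convex polyhedron, possibly empty. The rays from a point to a closed chamber at
infinity form a flat sector, which lies in an apartment.
\end{itemize}

\begin{lemma}\label{l:ruled}
Let $x,y,z\in Y$. The union $Z(x,y,z)$ of the segments from $x$ to the points
of $[y,z]$ is a finite union of possibly degenerate Euclidean triangles, each
lying in an apartment.
\end{lemma}

\begin{proof}
Let $A$ be an apartment containing $[y,z]$ and let $p\in[y,z]\setminus\{x\}$.
In a generalized polygon every point has an antipode in every apartment. Hence,
$[x,p]$ extends to a ray which runs in $A$ beyond $p$. So $[y,z]$ is covered by
the sectors from $x$ to the $2m$ chambers at infinity of $A$. Each of them
meets $[y,z]$ in a closed segment or not at all.
\end{proof}

The following alternative is special to dimension two.

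\begin{lemma}\label{l:glue}
Let $f,f^*$ be isometric embeddings of a Euclidean half-disc with center $w$
into $Y$ which agree on the diameter. Assume that they do not agree on any
non-empty open set. Then their two arcs of directions at $f(w)$ have disjoint
interiors. Moreover, the map $f\cup f^*$ on the doubled half-disc sends every
segment through $w$ to a geodesic.
\end{lemma}

\begin{proof}
The two arcs are geodesics of length $\pi$ with the same end points in a graph
of girth $2\pi$. If they share an interior point, then they coincide. By (Y1),
the maps then agree on an initial piece of every radius, and thus on a small
triangle. This is excluded. Hence, the arcs form a circle of length $2\pi$.
Such a circle is isometrically embedded, so opposite radii are mapped to
segments which meet at angle $\pi$.
\end{proof}

\subsection{Trigons}

By a \emph{disc} we mean a closed topological disc, glued from finitely many
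Euclidean triangles, in which the total angle at every interior point is at
least $2\pi$. With its length metric it is a CAT(0) space
\cite[Chapter~II.5]{BH}. A \emph{flat triangle} in a disc is a subset which is,
in its own length metric, a non-degenerate Euclidean triangle. Flat triangles
are convex. A subset $K$ of a disc is \emph{flatly convex} if its intersection
with every flat triangle is convex. A map from a disc to $Y$ is \emph{straight}
if it is isometric on every flat triangle. Straight maps are $1$-Lipschitz.

\begin{dfn}[Trigon]
A \emph{trigon} is a disc $T$ with three distinct boundary points
$v_1,v_2,v_3$, called \emph{corners}, such that the angle at every other
boundary point is at least $\pi$. The boundary arc opposite to $v_i$ is the
\emph{side} $\partial_iT$, and $|T|$ denotes the area. We also admit the
\emph{trivial} trigon. It is a single point, which serves as all three corners
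and all three sides.
\end{dfn}

The sides of a trigon are geodesics of $T$. Their images under a straight map
need not be geodesics of $Y$.

\begin{lemma}\label{l:trigon}
Let $T$ be a trigon and let $f,f^*:T\to Y$ be straight.
\begin{itemize}
\item[(a)] Some point of $T$ has distance at most $\sqrt{|T|}$ from all three
sides.
\item[(b)] The set $\{f=f^*\}$ is a flatly convex compact polyhedron.
\item[(c)] If $f$ and $f^*$ agree at the corners, then $f=f^*$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $T$ is non-trivial.

(a) The closed sets $\{q\mid d(q,\partial_iT)=d(q,\partial T)\}$ cover $T$, and
the $i$-th one contains $\partial_iT$. By Sperner's covering lemma they have a
common point $q$. Let $r=d(q,\partial T)$. Since the curvature is non-positive,
the ball of radius $r$ about $q$ has area at least $\pi r^2$.

(b) Flat convexity follows from the uniqueness of geodesics in $Y$. By
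Lemma~\ref{l:ruled} we can triangulate $T$ such that each triangle is mapped by
$f$ into an apartment $A$ and by $f^*$ into an apartment $A^*$. By (Y3), the
points of the triangle which both maps send to $A\cap A^*$ form a convex
polyhedron. On it, $f=f^*$ is an affine equation.

(c) The function $u=d(f,f^*)$ is continuous, and it is convex on flat
triangles. Among the points where $u$ is maximal let $q$ be farthest from
$v_1$. If $q$ is not a corner, then there is a sector of angle $\pi$ at $q$. So
$q$ is an interior point of a segment which lies in a flat triangle, and $u$ is
constant on this segment. This contradicts the strict convexity of
$d(v_1,\cdot)^2$. Hence, $q$ is a corner and $u=0$.
\end{proof}

Every geodesic triangle of $Y$ spans a trigon.

\begin{prop}\label{p:fill}
For $y_1,y_2,y_3\in Y$ there are a trigon $T$ and a straight map
$f:T\to Z(y_1,y_2,y_3)$ with $f(\partial_iT)\subseteq[y_j,y_k]$ whenever
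$\{i,j,k\}=\{1,2,3\}$.
\end{prop}

\begin{proof}
If the three segments have a common point, we take the trivial trigon.
Otherwise we remove at every $y_i$ the common initial piece of the two segments
which start there. What remains is a simple closed curve made of three
segments.

By Lemma~\ref{l:ruled} and (Y3), the set $Z=Z(y_1,y_2,y_3)$ is a finite union
of triangles which intersect in convex polyhedra. We triangulate it by
Euclidean simplices such that our curve is an edge path. As $Z$ is
contractible, van Kampen's lemma provides a reduced diagram $f:T\to Z$ for this
path. Since the path is simple, $T$ is a topological disc. We give each of its
triangles the metric of its image.

The diagram is reduced, so adjacent triangles of $T$ have images with disjoint
interiors. By Lemma~\ref{l:glue}, every segment which avoids the vertices is
mapped to a local geodesic, and therefore to a geodesic. By continuity, $f$ is
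isometric on flat triangles. Hence, at every point of $T$ the directions are
mapped to a locally geodesic path of directions in $Y$. At an interior point
this path is closed, so its length is at least $2\pi$. At a boundary point
other than the three corners it joins opposite directions, so its length is at
least $\pi$.
\end{proof}

\subsection{Trimming and doubling}

We need two ways to produce new trigons from a given one.

\begin{lemma}[Trimming]\label{l:trim}
Let $T$ be a non-trivial trigon. Let $K\subseteq T$ be a closed flatly convex
set which has the same interior as some compact polyhedron. Assume that
$\partial_3T\subseteq K$ and $v_3\notin K$. Then there is a non-trivial trigon
$T'\subseteq T$ with
$$\partial_1T'\subseteq\partial_1T,\qquad\partial_2T'\subseteq\partial_2T,
  \qquad\partial_3T'\subseteq K,$$
such that all but finitely many points of $\partial_3T'$ have a neighborhood in
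$T'$ in which $K$ is nowhere dense.
\end{lemma}

\begin{proof}
Let $K_0\subseteq K$ be the union of $\partial_3T$ and the closure of the
interior of $K$. Triangulate $T$ such that $K_0$ and the sides are
subcomplexes. Consider the simple edge paths $\beta$ in $K_0$ from
$\partial_1T$ to $\partial_2T$ which meet these two sides only in their end
points. One of them is $\partial_3T$. Each $\beta$ bounds, together with two
arcs of these sides, a disc containing $v_3$. Let $T'$ be such a disc of
minimal area.

No triangle of $T'$ with an edge on $\beta$ lies in $K_0$. Otherwise we replace
this edge by the other two edges of the triangle. The new path contains an
admissible one, which bounds a smaller disc. Hence, $K$ is nowhere dense in the
triangles of $T'$ along $\beta$.

Suppose that $T'$ has an angle less than $\pi$ at an interior vertex of
$\beta$. By flat convexity, $K$ then contains a neighborhood of this vertex in
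$T'$, which contradicts what we just proved. The angles along the other two
arcs are those of $T$. So $T'$ is a trigon.
\end{proof}

Now let $T$ be a non-trivial trigon and let $T^*$ be a second copy of it.
Gluing them along $\partial_3T$ gives a disc $\widehat T$, the \emph{double} of
$T$. Let $\gm=[v_3,p]$ be the shortest segment in $T$ from $v_3$ to
$\partial_3T$. For $j=1,2$ it meets the side $[v_3,v_j]$ in a segment
$[v_3,c_j]$. If $p=v_j$, let $T_j$ be the trivial trigon $\{v_j\}$. Otherwise
let $T_j\subseteq\widehat T$ be the union of the region bounded by the geodesic
triangle $(v_j,c_j,p)$ and of its mirror image. If $T$ is trivial, then
$\widehat T$, $\gm$, $T_1$ and $T_2$ all denote the point $T$.

\begin{lemma}[Doubling]\label{l:double}
Let $T$ be a non-trivial trigon.
\begin{itemize}
\item[(a)] $T_j$ is a trigon with corners $v_j,c_j,c_j^*$, and
$|T_1|+|T_2|=2|T|$.
\item[(b)] At least one of the points $c_1,c_2$ equals $v_3$.
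\item[(c)] Let $\theta$ be the angle of $T$ at $v_1$. If $\theta\ge\pi/2$,
then $T_1$ is trivial. Otherwise $T_1$ has the angle $2\theta$ at $v_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p\ne v_j$. Since $\gm$ is a geodesic, the angles of $T_j$ at the interior
points of $[c_j,p]$ are at least $\pi$. Since $p$ is the nearest point, the
angle between $\gm$ and $[p,v_j]$ is at least $\pi/2$. So the angle of $T_j$ at
$p$ is at least $\pi$. The two regions tile $T$, and (a) follows. Statement (b)
holds because the two sides at $v_3$ meet only in $v_3$. Finally, by the first
variation formula and convexity, $p=v_1$ if and only if $\theta\ge\pi/2$. This
gives (c).
\end{proof}


\section{Spectral theory}\label{s:spectrum}

In this section we prove the Haagerup inequality. In the last subsection we
apply it to periodic operators on buildings.

\subsection{The Haagerup inequality}

\begin{thm}\label{t:main}
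Every uniform lattice on a space of small rank has rapid decay.
\end{thm}

We deduce the theorem from the next proposition. It says that the slope of a
linear bound for $M$ can be halved at a fixed additive cost.

\begin{prop}\label{p:halve}
There is $C_0$ such that, for all $a\in\R$ and $0<\lm\le\lm_0$, the following
holds. If $M(t)\le a+\lm t$ for all $t\ge0$, then $M(t)\le a+C_0+\lm t/2$ for
all $t\ge0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Starting from \eqref{e:linear}, the proposition gives
$M(t)\le a_0+C_0j+2^{-j}\lm_0t$ for all $j\ge0$. Hence,
$M(t)\le C\log(2+t)$.

Let $u,v,w\ge0$ be supported in $B_t$, and assume that
$N=\sum_{abc=e}u(a)v(b)w(c)$ is positive. Draw $(a,b,c)$ with $abc=e$ with
probability $u(a)v(b)w(c)/N$, and let $x=(e,a,ab)$. The entropies of the three
sides of $x$ are the Shannon entropies of $a$, $b$ and $c$. We have
$$\log N=H(x)+\EE\log u(a)+\EE\log v(b)+\EE\log w(c).$$
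Jensen's inequality yields $\EE\log u(a)\le\log\|u\|_2-H(x_1,x_2)/2$, and
likewise for $v$ and $w$. Therefore,
$N\le e^{M(t)/2}\|u\|_2\|v\|_2\|w\|_2$. By duality we obtain \eqref{e:RD} in
the case that both $u$ and $v$ are supported in $B_t$.

To remove the restriction on $v$, let $\tilde u(g)=\overline{u(g^{-1})}$,
$h_0=\tilde u*u$ and $h_{j+1}=h_j*h_j$. Then
$$\|h_0\|_2\le C(1+t)^\ka\|u\|_2^2,\qquad
  \|h_{j+1}\|_2\le C(1+2^{j+1}t)^\ka\|h_j\|_2^2.$$
The trace of the regular representation is faithful. So the squared norm of
convolution by $u$ equals $\lim_j\|h_j\|_2^{2^{-j}}$. By the two inequalities
this limit is at most $C'(1+t)^{2\ka}\|u\|_2^2$.
\end{proof}

The proof of Proposition~\ref{p:halve} occupies the next three subsections.

\subsection{Random trigons}

Assume that the proposition is false. Then for every $n\ge1$ there are
$a_n\in\R$, $0<\lm_n\le\lm_0$ and a random triple $x^{(n)}$ of diameter at most
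$s_n$ such that
\begin{equation}\label{e:assume}
  M(t)\le a_n+\lm_nt\ \text{ for all }t\ge0,\qquad
  \de(x^{(n)})>a_n+n+\lm_ns_n/2.
\end{equation}
It follows that $W_n=\lm_ns_n$ exceeds $2n$. In particular, $s_n\to\infty$.

From now on all probability spaces, tuples and random points depend on $n$,
which we mostly suppress. Limits in $n$ and the symbols $o(\cdot)$ and
$O(\cdot)$ refer to a fixed non-principal ultrafilter. Asymptotic cones are
taken with respect to the scales $s_n$.

We use the following \emph{diagonal argument}. Consider countably many
conditions $\lim_nh^l_n(\sigma_n)\le0$, $l\ge1$, on a sequence $(\sigma_n)$.
Suppose that, for every $j$, some sequence $(\sigma^j_n)$ satisfies the first
$j$ conditions up to an error $1/j$. Then one sequence satisfies all of them.
Indeed, take $\sigma_n=\sigma_n^j$ for the largest $j\le n$ such that
$h_n^l(\sigma_n^j)\le2/j$ for all $l\le j$.

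A \emph{shape} $S$ is a family of trigons $T^\al$, one for each factor of $X$,
which are trivial for the factors of type (X3). We regard $S$ as their disjoint
union. This defines $\partial_iS$ and $|S|$, and also the double $\widehat S$
and the shapes $S_1,S_2$ of Lemma~\ref{l:double}. A \emph{realization} of $S$
is a family of random points $f(q)\in X^\al$, $q\in T^\al$, such that
$$\lim_n\,\max_{\text{samples}}\big|d(f(q),f(q'))/s_n-d(q,q')\big|=0$$
whenever $q$ and $q'$ lie in a common flat triangle. Equivalently, for every
choice of one sample for each $n$, the \emph{limit map} is straight on every
$T^\al$. Here the cone is based at the images of any point of $T^\al$.
Realizations of $\widehat S$ are defined in the same way.

\begin{dfn}[Known and hidden points]
Let $f$ be a realization and let $E$ be a tuple. A point $q$ is \emph{known} to
$E$ if $R(f(q)\mid E)=o(s_n)$. It is \emph{hidden} from $E$ if
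$$\lim_{\eps\to0}\ \lim_n\ \sup_\ph\
  \PP\big(d(f(q),\ph(E))\le\eps s_n\big)=0,$$
where $\ph$ runs through all equivariant maps into the factor containing
$f(q)$.
\end{dfn}

A \emph{bounded extension} of $E$ is a tuple $E'$ which contains $E$ and takes
$O(1)$ values for given $E$. In this case $H(E')\le H(E)+O(1)$.

\begin{lemma}\label{l:known}
Let $f$ be a realization and let $E$ be a tuple.
\begin{itemize}
\item[(a)] The set of points known to $E$ is closed and flatly convex. If it
contains the corners of a trigon, then it contains the whole trigon.
\item[(b)] Hidden points stay hidden if $E$ is replaced by a bounded extension,
or if the probability measure is replaced by one with density $O(1)$.
\item[(c)] Let $Q$ be a countable set of points hidden from $E$ and let
$\eta>0$. In the copy over $E$ there is an event $G$ with
$\lim\PP(G)\ge1-\eta$ such that $\lim d(f(q),f^*(q))/s_n>0$ for all $q\in Q$
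and all choices of samples in $G$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Normalize at $E$. A point is known if and only if any two limit maps coming
from samples with the same values of $E$ agree at this point. Now apply
Lemma~\ref{l:trigon}. (The argument for flat convexity applies to every disc.)

(b) If $E'$ takes at most $N$ values for given $E$, then $\ph(E')$ is always
among the values of $N$ equivariant functions of $E$. So the supremum in the
definition grows at most by the factor $N$. The second statement is clear.

(c) Given $E$, the point $f^*(q)$ is independent of $f(q)$. Thus
$\PP(d(f(q),f^*(q))\le\eps s_n)$ is bounded by the supremum in the definition.
Write $Q=\{q_1,q_2,\dots\}$. Choose $\eps_l>0$ such that this probability, for
$q_l$ and $\eps_l$, has a limit less than $2^{-l}\eta$. Let $G$ be the event
that $d(f(q_l),f^*(q_l))>\eps_ls_n$ for all $l\le l(n)$, where $l(n)$ tends to
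infinity sufficiently slowly.
\end{proof}

\begin{dfn}[State]
A \emph{state} $\sigma$ of shape $S$ is a sequence of random triangles together
with a realization of $S$ on the same probability spaces, such that all points
of $\partial_iS$ are known to $E_i$ for $i=1,2,3$. Its \emph{value} is
$$\nu(\sigma)=\lim_n\frac{\de-a_n}{W_n}\in[-\infty,\infty].$$
We write $\Phi(S)$ for the supremum of the values of all states of shape $S$.
\end{dfn}

Conditioning a state on an event gives a state of the same shape, and known
points stay known. Changes of the defect by $o(W_n)$, in particular by $O(1)$,
do not affect the value.

\begin{lemma}\label{l:start}
We have $\Phi(S)\le4L\sqrt{|S|}$ for all shapes $S$, and $\Phi(S)\ge1/2$ for
some shape $S$.
\end{lemma}

\begin{proof}
Consider a state of shape $S$. Choose $q^\al\in T^\al$ by
Lemma~\ref{l:trigon}~(a), and let $p$ be the random point of $X$ with
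coordinates $f(q^\al)$. Then $R(p\mid E_i)\le(2\sqrt{|S|}+o(1))s_n$ for all
$i$. The first claim follows from Lemma~\ref{l:center} and \eqref{e:assume}.

For the second claim let $y_1,y_2,y_3$ be the coordinates in $X^\al$ of the
points $x_i^{(n)}o$. In a factor of type (X1) or (X2), let $z(s,t)$ be the
point at the fraction $t$ of the segment from $y_1$ to the point at the
fraction $s$ of $[y_2,y_3]$. This map is $s_n$-Lipschitz in each of the
variables $s,t\in[0,1]$. We record all distances between the points $z(s,t)$
with $s,t\in k_n^{-1}\Z$, up to the precision $s_n/k_n$. In a factor of type
(X3) we record the three distances between the $y_i$ up to the same precision.
If the integers $k_n$ tend to infinity slowly enough, then there are only
$e^{o(W_n)}$ possible records. We condition on a record for which the defect is
largest. By Subsection~\ref{s:entropy} and \eqref{e:assume}, the defect is then
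at least $a_n+W_n/2-o(W_n)$.

In a factor of rank two, the limit of $z$ parametrizes the set $Z$ of
Lemma~\ref{l:ruled} for the limit triangle. After the conditioning, the
distances between the limits of the points $z(s,t)$ do not depend on the choice
of samples. Apply Proposition~\ref{p:fill} for one choice to obtain $T^\al$.
For $q\in T^\al$ fix parameters $(s,t)$ of its image and put $f(q)=z(s,t)$.
Then all limit maps are straight. They send a point of $\partial_iT^\al$ to a
fixed fraction of the $i$-th side of the limit triangle, so this point is known
to $E_i$.

In a factor of type (X3) the limit triangle is a tripod whose side lengths do
not depend on the samples. We realize the trivial trigon by the point on a
geodesic from $y_1$ to $y_2$ whose distance from $y_1$ is the Gromov product of
$y_2$ and $y_3$ at $y_1$. Its limit is the center of the tripod, so it is known
to all three sides. We have found a state of value at least $1/2$.
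\end{proof}

We will reach a contradiction by showing that $\Phi\le0$.

\subsection{Free sides}

The $i$-th side of a state is called \emph{free} if, in every non-trivial
$T^\al$, all but finitely many points of $\partial_iT^\al$ have a neighborhood
in which the points hidden from $E_i$ are dense.

\begin{prop}\label{p:free}
Let $\Phi(S)>0$. Then there is a state of value $\Phi(S)$ and of some shape
$S'$ with $|S'|\le|S|$ such that all sides are free. Moreover, all corner
angles of the non-trivial trigons of $S'$ are at least $\pi/6$.
\end{prop}

\begin{proof}
\emph{Step 1: An optimal state.} Fix a countable dense subset $Q$ of $S$ which
is also dense in every side. It suffices to give a realization on $Q$, provided
that its limit maps are $1$-Lipschitz there. Indeed, we can extend it to any
other point $q$ by using points of $Q$ which approach $q$ slowly as
$n\to\infty$. Hence, being a state of shape $S$ amounts to countably many
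conditions, and the diagonal argument applies. It shows that there are states
of shape $S$ and value $\Phi(S)$. We call them optimal.

Enumerate the pairs $(q,i)\in Q\times\{1,2,3\}$. We say that a state knows
$(q,i)$ if $q$ is known to $E_i$. Going through the list, we accept a pair if
some optimal state knows it together with all pairs accepted before. By the
diagonal argument there is an optimal state $\sigma$ which knows all accepted
pairs.

We claim that in $\sigma$ every $q\in Q$ is known to $E_i$ or hidden from
$E_i$. Suppose that $q$ is not hidden. Then there are maps $\ph$ and numbers
$\eps_n\to0$ such that the event $G=\{d(f(q),\ph(E_i))\le\eps_ns_n\}$ has a
positive limit probability $c$. Let $\sigma_G$ be $\sigma$ conditioned on $G$.
Conditioning on the complement gives a value of at most $\Phi(S)$. Therefore,
$$\Phi(S)\le c\,\nu(\sigma_G)+(1-c)\Phi(S).$$
So $\sigma_G$ is optimal. It knows $(q,i)$ and all accepted pairs. Hence,
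$(q,i)$ was accepted, which proves the claim.

\emph{Step 2: Trimming.} Let $T$ be a non-trivial trigon of $S$, and let
$K_i\subseteq T$ be the set of points known to $E_i$. It is closed and flatly
convex, and it contains $\partial_iT$. Apply Lemma~\ref{l:known}~(c) to the
points of $Q$ which are hidden from $E_i$. We obtain two limit maps whose
coincidence set $C$ in $T$ satisfies $K_i\subseteq C$ and
$C\cap Q\subseteq K_i$. So $K_i$ has the same interior as $C$, which is a
polyhedron by Lemma~\ref{l:trigon}~(b).

If $v_3\in K_3$, then $v_3$ is known to all three sides, and we replace $T$ by
the trivial trigon $\{v_3\}$. Otherwise we replace $T$ by the trigon which
Lemma~\ref{l:trim} gives for $K=K_3$. The points of $Q$ outside $K_3$ are
hidden, so the third side is now free. We treat the first and the second side
of the new trigon in the same way, using the traces of $K_1$ and $K_2$ on it.
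This only shortens the sides treated before, so they stay free. Doing this in
every factor and restricting $f$, we obtain a state of a shape $S'\subseteq S$
with free sides. The tuples are unchanged, and so is the value.

\emph{Step 3: The angles.} Consider a corner, say $v_1$, of a non-trivial
trigon $T$ of $S'$. Draw a sample. For $i=2,3$ draw two further samples with
the same value of $E_i$, all independently given the first sample. We apply
Lemma~\ref{l:known}~(c) to the six relevant pairs, with $\eta<1/6$. Together
with Lemma~\ref{l:glue} this gives a limit map $f$ with the following property.
At all but finitely many points of $\partial_2T\cup\partial_3T$, the two
directions of the image of the side are joined by three arcs with disjoint
interiors. Hence, these directions are vertices of the space of directions. By
(Y2), the directions of both sides at $f(v_1)$ are vertices as well.

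If the angle of $T$ at $v_1$ is less than $\pi$, then it equals the distance
between these two vertices, since $f$ is straight. This angle is positive, so
it is at least $\pi/m\ge\pi/6$.
\end{proof}

\subsection{Flipping a diagonal}

\begin{prop}\label{p:flip}
Let $\sigma$ be a state of shape $S$ and of finite value such that the two
sides at $v_1$ are free. For every $\eps>0$ there are states
$\sigma_1,\sigma_2$ of the shapes $S_1,S_2$ with
$$\nu(\sigma_1)+\nu(\sigma_2)\ge2\nu(\sigma)-\eps,$$
such that the two sides of $\sigma_1$ at $v_1$ are free.
\end{prop}

\begin{proof}
\emph{Step 1: The quadrilateral.} In every factor the corner $v_j$ is known to
both side tuples which contain $V_j$. We round $f(v_j)$ at a suitable scale
$o(s_n)$ with respect to an entry of $V_j$, and we append the result to $V_j$
and to these two side tuples. For the sides this is a bounded extension. So the
value does not decrease, and free sides stay free. Thus we may assume that
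$v_j$ is known to $V_j$ in every factor.

Take the copy over $E_3$. Then $V_1^*=V_1$ and $V_2^*=V_2$. With
$V=(V_1,V_2,V_3)$ we have
\begin{align*}
  H(V,V_3^*)&\ge H(V)+H(V_3^*\mid V,E_3)\\
  &=H(V)+H(V_3\mid E_3)\ge2H(V)-H(E_3).
\end{align*}
Hence, the defect of the quadrilateral,
$$\de_4=2H(V,V_3^*)-H(E_1)-H(E_2)-H(E_1^*)-H(E_2^*),$$
satisfies $\de_4\ge2\de$. On the other hand, let $D$ be any tuple which
contains $V_3$ and $V_3^*$. Under every probability measure, \eqref{e:submod}
gives
\begin{equation}\label{e:cut}
  \de_4\le\sum_{j=1,2}\big(2H(V_j,D)-H(D)-H(E_{j'})-H(E_{j'}^*)\big).
\end{equation}
Here and below $j'=3-j$, so that $E_{j'}$ belongs to the side $[v_3,v_j]$.

\emph{Step 2: Excluding folds.} Let $0<\eta<1/2$. Let $G$ be the event of
Lemma~\ref{l:known}~(c) for a countable dense subset of the points hidden from
$E_3$. For samples in $G$ the limit maps of $f$ and $f^*$ agree on
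$\partial_3S$. Since this side is free, Lemma~\ref{l:glue} applies at all but
finitely many of its points. As in the proof of Proposition~\ref{p:fill}, the
union of the two limit maps is straight. So, conditioned on $G$, the family
$f\cup f^*$ is a realization of $\widehat S$.

On the complement of $G$ we use \eqref{e:cut} with $D=(V_3,V_3^*)$. Both terms
are defects of random triangles. Each of their side tuples knows a corner, and
in each factor all points $f(q),f^*(q)$ are within $O(s_n)$ of each other. By
Lemma~\ref{l:center} and \eqref{e:assume}, the conditioned defect $\de_4$ is at
most $2a_n+C_SW_n$. Here $C_S$ depends on $S$ but not on $\eta$. Up to $O(1)$,
the unconditioned $\de_4$ is the average of the two conditioned ones. Hence, if
$\eta$ is small enough, then conditioned on $G$ we have
\begin{equation}\label{e:good}
  \lim_n\frac{\de_4-2a_n}{W_n}\ge2\nu(\sigma)-\eps.
\end{equation}
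For the rest of the proof we condition on $G$.

\emph{Step 3: The new diagonal.} We use the notation of Lemma~\ref{l:double} in
every factor. Let $P$ be a finite subset of the union of the segments $\gm$
which contains the points $v_3,c_1,c_2,p$, and which divides each non-trivial
$\gm$ into pieces lying in flat triangles. Let $P_j$ consist of the points of
$P$ on the segments $[v_3,c_j]$. Every statement below has a starred version.

The points of $P_j$ are known to $E_{j'}$. Moreover, the points of $P_{j'}$ are
known to $(V_j,V_3,V_3^*)$. This is clear in a factor with $c_{j'}=v_3$. In any
other factor we have $c_j=v_3$ by Lemma~\ref{l:double}~(b). Then $T_j$ has the
corners $v_j,v_3,v_3^*$ and contains $\gm$, so Lemma~\ref{l:known}~(a) applies.
Choose $1\le r=o(s_n)$ larger than the finitely many numbers
$R(\cdot\mid\cdot)$ which occur in these statements. Let $g$ be an entry of
$V_3$ and put
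$$U_j=\big(V_3,(\pi_r(g,f(q)))_{q\in P_j}\big),\qquad A_j=(V_j,U_j,U_j^*).$$
Then $(E_{j'},U_j)$ is a bounded extension of $E_{j'}$, and
$(A_j,U_{j'},U_{j'}^*)$ is a bounded extension of $A_j$.

The tuple $A_j$ knows $P_j$ and the corners of $S_j$. By
Lemma~\ref{l:known}~(a) it knows all of $S_j$, and therefore all of $P$. Choose
a second scale $1\le r'=o(s_n)$ which exceeds $R(f(q)\mid A_j)$ and
$R(f^*(q)\mid A_j)$ for $q\in P$ and $j=1,2$. Put
$$U=\big(U_1,U_2,(\pi_{r'}(g,f(q)))_{q\in P}\big),\qquad D=(U,U^*).$$
Then $(A_j,D)$ is a bounded extension of $A_j$ for $j=1,2$. Moreover, $D$ knows
$P$ and $P^*$. By flat convexity it knows the segments $\gm$ and $\gm^*$.

\emph{Step 4: The new states.} Let $\sigma_j$ have the vertex tuples
$V_j,U_j,U_j^*$, the side tuples $D$, $(E_{j'}^*,U_j^*)$, $(E_{j'},U_j)$, and
the restriction of $f\cup f^*$ to $S_j$ as its realization. By Step~3 this is a
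state of shape $S_j$, and its defect differs by $O(1)$ from the $j$-th term in
\eqref{e:cut}. Together with \eqref{e:good} this proves the inequality.

The two sides of $S_1$ at $v_1$ are contained in $\partial_2S$ and in its
mirror image. Their tuples are bounded extensions of $E_2$ and $E_2^*$.
Moreover, conditioning on $G$ changes the law of each of the two samples by a
bounded density. By Lemma~\ref{l:known}~(b) both sides are free.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:halve}]
Let $\rho$ be the smallest number such that $\Phi(S)\le\rho\sqrt{|S|}$ for all
shapes $S$. By Lemma~\ref{l:start} we have $0<\rho\le4L$.

Let $\Phi(S)>0$ and $\eps>0$, and let $\sigma^0$ be the state from
Proposition~\ref{p:free}. For $l=1,2,3$ we apply Proposition~\ref{p:flip} to
$\sigma^{l-1}$. We call the first resulting state $\sigma^l$ and the second one
$\tau^l$. Their values are finite, since each is bounded above and their sum is
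bounded below. In $\sigma^0$ the angles at $v_1$ are at least $\pi/6$. By
Lemma~\ref{l:double}~(c), they are at least $2\pi/3$ in the non-trivial trigons
of $\sigma^2$. So all trigons of $\sigma^3$ are trivial, and
$\nu(\sigma^3)\le0$.

Let $b_l$ be the area of the shape of $\tau^l$. By Lemma~\ref{l:double}~(a) we
have $\sum_{l=1}^32^{-l}b_l\le|S|$. The Cauchy-Schwarz inequality now gives
$$\Phi(S)-\eps\le\sum_{l=1}^32^{-l}\nu(\tau^l)
  \le\rho\sum_{l=1}^32^{-l}\sqrt{b_l}\le\rho\sqrt{\tfrac78\,|S|}.$$
As $S$ and $\eps$ were arbitrary, we get $\rho\le\sqrt{7/8}\,\rho$. This
contradicts $\rho>0$.
\end{proof}

\subsection{Periodic operators on buildings}

We return to the setting of \cite{KPP}. Let $F$ be the set of faces of a
locally finite $2$-dimensional Euclidean or hyperbolic building. Let $\Gamma$
be a uniform lattice acting by automorphisms, and let $F_0$ be a set of
representatives of its orbits in $F$. An operator $A$ on $\ell^2(F)$ is
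\emph{periodic of range $r$} if it commutes with $\Gamma$ and its matrix
entries vanish for faces of combinatorial distance larger than $r$. If $A$ is
selfadjoint, let $\mu$ be the sum of the spectral measures of the indicator
functions $1_f$, $f\in F_0$. This measure is comparable to the density of
states.

\begin{thm}\label{t:periodic}
There are $C,\ka>0$ such that every periodic operator $A$ of range $r$
satisfies
$$\max_{f\in F_0}\|A1_f\|\le\|A\|\le C(1+r)^\ka\max_{f\in F_0}\|A1_f\|.$$
If $A$ is selfadjoint, then there is $c>0$ such that
$\mu([\lm-\eps,\lm+\eps])\ge c\,\eps^{6\ka}$ for all $\lm$ in the spectrum of
$A$ and all $0<\eps\le1$.
\end{thm}

Thus, the density of states of a periodic Schr\"odinger operator never vanishes
to infinite order at a point of the spectrum. For upper bounds on spectral
measures of infinite graphs we refer to \cite{Bo}.

\begin{proof}
The formula $J\psi(f,g)=|\Gamma_f|^{-1/2}\psi(gf)$ defines an isometry from
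$\ell^2(F)$ into $\ell^2(F_0\times\Gamma)$. The operator $JAJ^*$ is a finite
matrix of right convolutions. Its entries are supported in $B_{C(1+r)}$ and
have $\ell^2$-norm at most $\max_{f\in F_0}\|A1_f\|$. So the first statement
follows from Theorem~\ref{t:main}.

Let $b=2\|A\|+1$. The operator $(1-(A-\lm)^2/b^2)^N$ has norm one and range
$2Nr$. Applying the first statement to it gives
$$1\le C'N^{2\ka}\big(\mu([\lm-\eps,\lm+\eps])+e^{-2N\eps^2/b^2}\big).$$
The choice $N=\lceil\eps^{-3}\rceil$ proves the claim for small $\eps$. The
remaining $\eps$ are covered by decreasing $c$.
\end{proof}


\section{Examples}\label{s:examples}

In this section we describe groups to which Theorem~\ref{t:main} applies, and
we comment on its limits.

\subsection{Buildings and semisimple groups}

\begin{example}[Euclidean buildings]
Theorem~\ref{t:main} covers the uniform lattices on all locally finite
buildings of types $\widetilde C_2$ and $\widetilde G_2$. These include the
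cocompact lattices in $Sp_4(k)$ and $G_2(k)$ for a non-archimedean local field
$k$. They also include the lattices on exotic buildings, such as the
non-residually finite groups of \cite{TW}.
\end{example}

An almost simple algebraic group over a local field acts properly and
cocompactly on its symmetric space or Bruhat-Tits building. In rank one this
space is Gromov hyperbolic, and in rank zero it is a point. So we obtain the
following case of Valette's conjecture.

\begin{cor}
For $i=1,\dots,l$ let $G_i$ be a connected almost simple algebraic group over a
local field $k_i$, of $k_i$-rank at most two. Then every cocompact lattice in
$G_1(k_1)\times\dots\times G_l(k_l)$ has rapid decay.
\end{cor}

\begin{example}[Lie groups]
Besides the groups of type $A_2$, this applies to $Sp_4(\R)$, $Sp_4(\C)$,
$SO(2,n)$, $SU(2,n)$, $Sp(2,n)$, $SO^*(10)$, $E_{6(-14)}$, $G_{2(2)}$ and
$G_2(\C)$.
\end{example}

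\subsection{The Baum-Connes conjecture}

Lafforgue \cite{La2} proved the Baum-Connes conjecture, without coefficients,
for every group with rapid decay which acts properly, cocompactly and
isometrically on a locally finite Euclidean building or on a symmetric space of
non-compact type. Theorem~\ref{t:main} supplies the hypothesis of rapid decay.

\begin{cor}
Let $\Gamma$ be a uniform lattice on a locally finite $2$-dimensional Euclidean
building, or on a symmetric space of non-compact type whose irreducible factors
have rank at most two. Then $\Gamma$ satisfies the Baum-Connes conjecture. If
$\Gamma$ is torsion-free, then $0$ and $1$ are the only idempotents in its
reduced $C^*$-algebra.
\end{cor}

For the passage from the first statement to the second one see \cite{Va}.

\begin{rmk}
Cocompactness is used in Lemma~\ref{l:round} and cannot be dropped, since
$SL_3(\Z)$ does not have rapid decay \cite{Jo}. The restriction on the rank
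enters through Lemma~\ref{l:glue}. In a building of dimension three, two flat
half-discs can meet along a segment at an angle strictly between $0$ and $\pi$.
The double of a straight map is then not straight, and our argument no longer
shows that the new diagonal is known to both new triangles.
\end{rmk}


\end{document}
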